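\documentclass[11pt]{amsart}

\usepackage{mathpazo}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks,linkcolor=blue,citecolor=red,urlcolor=red}
\addtocontents{toc}{\setcounter{tocdepth}{1}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\sG}{\mathsf G}
\newcommand{\GC}{\mathsf G_{\C}}
\newcommand{\sK}{\mathsf K}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PSp}{\mathsf{PSp}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cK}{\mathcal K}
\newcommand{\Sym}{\mathbf{Sym}}
\newcommand{\Flag}{\mathbf{Flag}}
\newcommand{\bd}{\mathbf d}
\newcommand{\bb}{\mathbf b}
\newcommand{\bl}{\boldsymbol\ell}
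\newcommand{\wX}{\widetilde X}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}

\title{Cyclic surfaces and the asymptotic holonomy of Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sG$ be a split real simple Lie group with Coxeter number $h\geq3$. A holomorphic differential $q$ of degree $h$ on a closed Riemann surface defines both a flat metric with cone points and a cyclic surface whose holonomy is a Hitchin representation into $\sG$. We compute the Jordan projection of the holonomy of every closed curve from its flat geodesic representative. The relative error is bounded by a constant, depending only on $\sG$ and the genus, divided by the flat systole. This solves the Hitchin WKB problem for these Higgs bundles, for all curves and in all Lie types, with an error that stays bounded along rays. The leading term was previously known for $\PSL(3,\R)$ and $\PSp(4,\R)$. For $\PSL(n,\R)$ and curves in regular directions, we also compute the constant term.
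\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A nonzero holomorphic differential $q$ of degree $h$ on a closed Riemann surface $X$ defines a flat metric $|q|^{2/h}$, with cone points at the zeros of $q$. If $h$ is the Coxeter number of a split real simple Lie group $\sG$, then $q$ also defines a cyclic Higgs bundle in the Hitchin section, and hence a Hitchin representation $\rho_q:\pi_1(X)\to\sG$. The flat metric is explicit, while the representation is obtained by solving a system of nonlinear elliptic equations. In this paper we read the eigenvalues of $\rho_q$ from the flat metric, up to an error which does not grow when $q$ is scaled.

Throughout, $X$ has genus $g\geq2$, and $\sG$ is adjoint and of rank at least two. Hitchin \cite{Hitchin} parameterized a component of the $\sG$-character variety by tuples of holomorphic differentials on $X$. The representations $\rho_q$ are those for which only the differential of top degree is nonzero. When $\sG$ has rank two, Labourie \cite{LabourieCyclic} proved that every Hitchin representation is of this form for a unique pair $(X,q)$, where $q=0$ is allowed.

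The \emph{Hitchin WKB problem} of Katzarkov, Noll, Pandit and Simpson \cite{KNPS} asks for the growth of the holonomy when the Higgs field is multiplied by a parameter $t\to\infty$. In our setting it concerns the ray $\rho_{t^hq}$. Along straight segments which avoid the zeros of $q$, the answer is given by work of Loftin \cite{Loftin}, Collier--Li \cite{CollierLi} and Mochizuki \cite{Mochizuki}. However, the flat geodesic representative of a closed curve usually passes through zeros. Its holonomy is then a product of exponentially large matrices, and the local results give only an upper bound. One has to decide whether the leading terms cancel at the zeros.

Loftin, Tamburelli and Wolf \cite{LTW} proved that they do not cancel for $\PSL(3,\R)$, and Ma \cite{Ma} recently treated rays of quartic differentials, that is, $\PSp(4,\R)$. Both proofs rely on the Stokes data of a model solution on the plane. To our knowledge, all other cases were open. This includes the third group of rank two, $\sG_2'$, whose difficulty is pointed out in \cite{Ma}. We treat all groups at once, without computing Stokes data.

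\subsection{The holonomy of cyclic surfaces}
Let $\fa^+\subset\fa$ be a closed Weyl chamber in a Cartan subspace and let $\lambda:\sG\to\fa^+$ be the Jordan projection. In \textsection\ref{ss:grading} we recall a linear parameterization $H:\C\to\fa$ of a Coxeter plane. The Weyl conjugate $H^+(v)\in\fa^+$ of $H(v)$ only depends on $v^h$. For $\PSL(n,\R)$, we have $h=n$, the vector $\lambda$ lists the logarithms of the moduli of the eigenvalues, and $H^+(v)$ lists the numbers
\[2\re\big(e^{2\pi\ii j/n}v\big),\qquad j=1,\dots,n,\]
in decreasing order.

The flat geodesic representing $\gamma\in\pi_1(X)\setminus\{1\}$ is a concatenation of straight segments $c_1,\dots,c_l$. Let $\ell_q(\gamma)$ be its length, and define its \emph{vector length} by
\[\bl_q(\gamma)=\sum_{a=1}^lH^+\Big(\int_{c_a}q^{1/h}\Big)\in\fa^+.\]
The \emph{systole} $\sys(q)$ is the smallest value of $\ell_q$.

\begin{MainTheorem}\label{thmA}
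There is a constant $C$, depending only on $\sG$ and $g$, with the following property. For every pair $(X,q)$ with $\sys(q)\geq C$ and every nontrivial $\gamma\in\pi_1(X)$,
\[\big|\lambda(\rho_q(\gamma))-\bl_q(\gamma)\big|\leq C\,\frac{\ell_q(\gamma)}{\sys(q)}.\]
In particular, for every $q\neq0$ we have $\lambda(\rho_{t^hq}(\gamma))=t\,\bl_q(\gamma)+O(1)$ as $t\to+\infty$.
\end{MainTheorem}

\begin{remark}
There is no genericity assumption in Theorem \ref{thmA}. The zeros of $q$ may have any orders and may be arbitrarily close to one another, the segments $c_a$ may point in any directions, and $X$ may leave every compact set of the moduli space. We are not aware of an earlier uniform estimate of this kind, even for $\PSL(3,\R)$.
\end{remark}

There is a parallel statement for the $\rho_q$-equivariant minimal surface $f:\wX\to\Sym$ in the Riemannian symmetric space. Let $\bd$ be the $\fa^+$-valued distance of $\Sym$. For $x,y\in\wX$, let $d_q(x,y)$ and $\bd_q(x,y)$ be the length and the vector length of the flat geodesic from $x$ to $y$.

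\begin{MainTheorem}\label{thmB}
With $C$ and $(X,q)$ as in Theorem \ref{thmA}, all $x,y\in\wX$ satisfy
\[\big|\bd(f(x),f(y))-\bd_q(x,y)\big|\leq C\Big(1+\frac{d_q(x,y)}{\sys(q)}\Big).\]
\end{MainTheorem}

It follows that the limiting harmonic map to a Euclidean building is an embedding which preserves vector distances. We also identify the limits of the representations $\rho_{t^hq}$ in Parreau's compactification \cite{Parreau}, and the asymptotics of their entropies, see \textsection\ref{ss:consequences}.

The error term in Theorem \ref{thmA} does not tend to zero in general. We compute its limit for $\sG=\PSL(n,\R)$. Call a direction $v$ \emph{regular} if the entries of $H^+(v)$ are distinct. Suppose that a geodesic passes through a zero of order $k$, arriving and leaving in regular directions. Let $\psi\in[\pi,\pi+2\pi k/n]$ be the angle on its left, and turn the outgoing direction to the left by $\psi-\pi$. For $1\leq d<n$, let $m\in\{0,\dots,k\}$ be the number of times the $d^{th}$ and $(d+1)^{st}$ entries of $H^+$ agree during this rotation. The \emph{$d^{th}$ weight} of the passage is
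\begin{equation}\label{eq:weight}
W_d=\prod_{a=1}^{d}\ \prod_{b=1}^{n-d}\frac{\sin\big(\pi(m+a+b-1)/(n+k)\big)}{\sin\big(\pi(a+b-1)/(n+k)\big)}.
\end{equation}
Let $\omega_d$ be the sum of the first $d$ coordinates on $\fa$.

\begin{MainTheorem}\label{thmC}
Let $\sG=\PSL(n,\R)$ and $q\neq0$. Suppose that all segments of a flat geodesic representing $\gamma$ have regular directions. Then, as $t\to+\infty$,
\[\omega_d\big(\lambda(\rho_{t^nq}(\gamma))\big)=t\,\omega_d(\bl_q(\gamma))+\sum\log W_d+o(1),\]
where the sum is over the passages of the geodesic through zeros of $q$. Simple zeros contribute nothing to the sum.
\end{MainTheorem}

Cyclic harmonic bundles can be described as \emph{cyclic surfaces}. These were introduced by Labourie \cite{LabourieCyclic}. Collier and Toulisse \cite{CT} interpreted them, for $\sG_2'$, as Frenet framings of holomorphic curves in $\mathbf H^{4,2}$, and used a Bochner formula to prove that they are infinitesimally rigid. We use a unitary frame for the harmonic metric, which we also call the Frenet frame, to study the limit curve of $\rho_q$ in the flag manifold. A Bochner formula for the Toda system shows that, away from the zeros, the frame is close to that of the cyclic surface of a constant differential. We then construct infinite paths which steer around the zeros while keeping their direction in a narrow sector. Each of them locates one point of the limit curve in the Frenet frame. Total positivity traps the rest of the curve between these points, including the endpoints of geodesics which run through zeros. This last step replaces the Stokes analysis.

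\subsection{Related results}
For $\PSL(2,\R)$, the comparison between hyperbolic lengths and the flat geometry of the Hopf differential is due to Wolf \cite{Wolf} and Minsky \cite{Minsky}. Reid \cite{Reid1,Reid2} reproved the theorem of \cite{LTW} in terms of a triangular Finsler metric and described the limiting geodesic currents. The planar models in rank two were studied by Dumas--Wolf \cite{DumasWolf}, Tamburelli--Wolf \cite{TW} and Evans \cite{Evans}. Sagman and Smillie \cite{SS} extended the local theory to arbitrary Higgs bundles. We say nothing about noncyclic rays.

Several of our ingredients are not new. Lemma \ref{lem:Bochner} is a version of the decoupling estimates of \cite{CollierLi,Mochizuki}, and our steered paths are noncritical in the sense of \cite{KNPS}. Parreau \cite{Parreau2} and Martone \cite{Martone} used Fock--Goncharov coordinates and positivity to describe actions on buildings, without Higgs bundles. Recovering Stokes data from a rotational symmetry, as we do for Theorem \ref{thmC}, is familiar from the $tt^*$-Toda equations \cite{GIL}.

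\subsection{Organization of the paper}
The Lie theory is collected in \textsection\ref{s:Lie}, and the flat geometry and the Frenet frame in \textsection\ref{s:cyclic}. In \textsection\ref{s:holonomy} we state our estimate on the limit curve, Proposition \ref{prop:key}, and deduce the three theorems from it. The estimate is proved in \textsection\ref{s:limitcurve}.

The letters $C$ and $c$ denote positive constants which may change from line to line. Except where stated otherwise, they depend only on $\sG$ and $g$.

\section{Lie theory and positivity}\label{s:Lie}
This section fixes notation and proves the one consequence of total positivity that we need. It is convenient to work in the complex adjoint group $\GC$, whose Jordan and Cartan projections restrict to those of $\sG$.

\subsection{The cyclic grading}\label{ss:grading}
Let $\fg$ be the Lie algebra of $\GC$ and $r$ its rank. Choose a maximal compact subgroup $\sK<\GC$ and a maximal torus $\sT<\sK$, and set $\fp=\ii\fk$. Let $Y\mapsto Y^*$ be the antilinear involution of $\fg$ which fixes $\fp$. We use the norm $|Y|^2=B(Y,Y^*)$, where $B$ is the Killing form.

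Choose positive roots for $\sT$. Let $\beta_0$ be the highest root and $\beta_1,\dots,\beta_r$ the negatives of the simple roots. Up to scale, there is a unique linear relation between $\beta_0,\dots,\beta_r$, and its coefficients are positive. Grading root spaces by minus their height modulo $h$ gives the cyclic grading of $\fg$, whose degree one part is
\[\fg_1=\fg_{\beta_0}\oplus\dots\oplus\fg_{\beta_r}.\]
No difference $\beta_i-\beta_j$ is a root. Hence every $\phi=\sum\phi_j\in\fg_1$ satisfies
\begin{equation}\label{eq:bracket}
[\phi,\phi^*]=\sum_{j=0}^r|\phi_j|^2\beta_j^\sharp,
\end{equation}
where $\beta_j^\sharp\in\ii\ft$ is dual to $\beta_j$. We can therefore fix, once and for all, an element $\Lambda=\sum\Lambda_j\in\fg_1$ with all $\Lambda_j\neq0$ and $[\Lambda,\Lambda^*]=0$. For $\PSL(n,\R)$ we take a cyclic permutation matrix. A different choice only multiplies $q$ by a constant.

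By Kostant \cite{Kostant}, $\Lambda$ is regular semisimple. Its centralizer is a Cartan subalgebra stable under $*$, and we let $\fa$ be its intersection with $\fp$. Fix a closed chamber $\fa^+\subset\fa$, with simple roots $\alpha_j$, fundamental weights $\omega_j$ and fundamental coweights $\check\omega_j$. For $Y\in\fp$, let $Y^+$ be the element of $\fa^+$ which is $\sK$-conjugate to $Y$. The map $Y\mapsto Y^+$ is $1$-Lipschitz. Define
\[H(v)=v\Lambda+\bar v\Lambda^*\in\fa\qquad\text{and}\qquad H^+(v)=H(v)^+,\qquad v\in\C.\]
The map $H$ is injective because $h\geq3$. Some element of $\sT$ acts on $\fg_1$ by $e^{2\pi\ii/h}$, so $H^+(v)$ only depends on $v^h$.

We call $\theta\in\R/2\pi\Z$ \emph{singular} if a root $\alpha$ of $\fa$ vanishes on $H(e^{\ii\theta})$, and \emph{regular} otherwise. We have $\alpha(H(e^{\ii\theta}))=2\re(e^{\ii\theta}\alpha(\Lambda))$ with $\alpha(\Lambda)\neq0$. Thus the singular directions form a finite set, invariant under $\theta\mapsto\theta+\pi$, and the Lipschitz functions
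\begin{equation}\label{eq:gap}
a_j(\theta):=\alpha_j\big(H^+(e^{\ii\theta})\big)\qquad\text{satisfy}\qquad a_j(\theta)\geq c\,\operatorname{dist}(\theta,\text{singular directions}).
\end{equation}

\subsection{Flags and Busemann functions}
Let $\Sym=\GC/\sK$, and let $\Flag$ be the full flag manifold of $\GC$. Let $\eta^+$ and $\eta^-$ be the flags of the chambers $\fa^+$ and $-\fa^+$, and let $\sU^\pm$ be the unipotent radicals of their stabilizers. For $k,k'\in\sK$, set
\[\delta_j(k\eta^+,k'\eta^+)=|\Ad(k)\check\omega_j-\Ad(k')\check\omega_j|\qquad\text{and}\qquad\delta=\max_j\delta_j.\]
These functions are $\sK$-invariant. Up to bounded factors, $\delta$ is a Riemannian distance on $\Flag$, and $\delta_j$ is the Riemannian distance between the projections to the $j^{th}$ minimal flag manifold $\Flag_j$.

For each $\theta$, choose $k$ in the normalizer of $\fa$ in $\sK$ with $H(e^{\ii\theta})\in\Ad(k)\fa^+$, and set $\eta_\theta=k\eta^+$. On the regular directions, $\eta_\theta$ is independent of choices and locally constant, and $\eta_{\theta+\pi}=k\eta^-$. More generally, the map $\Ad(k)Y^+\mapsto\Ad(k)\check\omega_j$ is well defined and continuous where $\alpha_j(Y^+)>0$, and it takes finitely many values on $\fa$. Hence
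\begin{equation}\label{eq:constant}
\delta_j(\eta_\theta,\eta_{\theta'})=0\quad\text{if $\theta$ and $\theta'$ lie in an interval on which $a_j>0$}.
\end{equation}

The \emph{Busemann function} $\bb_\eta:\Sym\to\fa$ of a flag $\eta=k\eta^+$ is defined by $\bb_\eta(kue^Y\sK)=Y$ for $u\in\sU^+$ and $Y\in\fa$. Its derivative along $\tau\mapsto\mathsf ge^{\tau Y}\sK$ at $\tau=0$, for $\mathsf g\in\GC$ and $Y\in\fp$, equals $\Pi(\mathsf g^{-1}\eta,Y)$, where
\[\Pi(k\eta^+,Y)=\text{orthogonal projection of }\Ad(k^{-1})Y\text{ to }\fa.\]
In particular $\bb_\eta$ is $1$-Lipschitz. If $\mathsf g$ is loxodromic with attracting flag $\eta$, then
\begin{equation}\label{eq:Jordan}
\lambda(\mathsf g)=\bb_\eta(\mathsf gp)-\bb_\eta(p)\qquad\text{for all }p\in\Sym.
\end{equation}
We also use two standard consequences of Kostant's convexity theorem \cite{Kostant2}:
\begin{equation}\label{eq:convexity}
\omega_j(\Pi(\eta,Y))\leq\omega_j(Y^+)\qquad\text{and}\qquad\omega_j(\bd(p,p'))=\max_{\eta\in\Flag}\omega_j\big(\bb_\eta(p')-\bb_\eta(p)\big).
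\end{equation}
Finally, write $\eta=k\eta^+$ and $\eta_\theta=k'\eta^+$. Since $H^+(e^{\ii\theta})=\sum a_j(\theta)\check\omega_j$, we have
\begin{equation}\label{eq:Pi}
\big|\Pi(\eta,H(e^{\ii\theta}))-H^+(e^{\ii\theta})\big|\leq\big|(\Ad(k')-\Ad(k))H^+(e^{\ii\theta})\big|\leq\sum_{j=1}^ra_j(\theta)\,\delta_j(\eta,\eta_\theta).
\end{equation}

\subsection{Positivity}
Choose root vectors $y_j$ for the roots $-\alpha_j$. Lusztig's semigroup $\sU^-_{>0}$ consists of the products $\exp(t_1y_{j_1})\cdots\exp(t_ly_{j_l})$ with all $t_a>0$, where $(j_1,\dots,j_l)$ is a reduced word for the longest element of the Weyl group \cite{Lusztig}.

\begin{definition}
A quadruple of flags is \emph{positive} if it lies in the $\GC$-orbit of $(\eta^+,u\eta^+,uu'\eta^+,\eta^-)$ for some $u,u'\in\sU^-_{>0}$.
\end{definition}

For each $j$ there is a finite dimensional representation $V_j$ of $\fg$ with a basis of weight vectors such that
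\begin{itemize}
\item one basis vector $v_j$ is a highest weight vector of weight $\omega_j$, and
\item the matrices of $y_1,\dots,y_r$ have nonnegative entries.
\end{itemize}
If $\fg$ is simply laced, take the canonical basis of the fundamental representation \cite[\textsection3]{Lusztig}. Otherwise, $\fg$ is the fixed subalgebra of a diagram automorphism of a simply laced algebra, each $y_i$ is a sum of Chevalley generators of that algebra, and we restrict one of its fundamental representations. The orbit of $[v_j]$ in $\mathbf P(V_j)$ is an embedded copy of $\Flag_j$.

\begin{lemma}\label{lem:squeeze}
Let $(\eta_1,\eta_2,\eta_3,\eta_4)$ be a positive quadruple, and let $1\leq j\leq r$. If $\delta(\eta_1,\eta^+)$, $\delta_j(\eta_3,\eta^+)$ and $\delta(\eta_4,\eta^-)$ are at most $\kappa$, then $\delta_j(\eta_2,\eta^+)\leq C\kappa$.
\end{lemma}

\begin{proof}
We may assume that $\kappa$ is small. The orbit of $(\eta^+,\eta^-)$ is open. After applying an element of $\GC$ at distance at most $C\kappa$ from the identity, and replacing $\kappa$ by $C\kappa$, we may thus assume that $\eta_1=\eta^+$ and $\eta_4=\eta^-$. Then $\eta_2=\mathsf gu\eta^+$ and $\eta_3=\mathsf guu'\eta^+$, where $\mathsf g$ fixes $\eta^\pm$ and so lies in the torus $\exp(\fa\otimes\C)$.

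The matrices $u-\mathrm{Id}$ and $u'-\mathrm{Id}$ have nonnegative entries and strictly lower the weights. Hence $uv_j$ and $uu'v_j$ both have $v_j$-coordinate $1$, and $0\leq uv_j\leq uu'v_j$ in each coordinate. The element $\mathsf g$ is diagonal. So, in the affine chart of $\mathbf P(V_j)$ centered at $[v_j]$, each coordinate of $[\mathsf guv_j]$ is bounded in modulus by the same coordinate of $[\mathsf guu'v_j]$. The latter is at most $C\kappa$.
\end{proof}

\section{Flat metrics and cyclic surfaces}\label{s:cyclic}
Fix a pair $(X,q)$ with $q\neq0$. We first record two facts about its flat metric, and then compare its cyclic surface with that of a constant differential.

\subsection{The flat metric}\label{ss:flat}
All distances on $\wX$ refer to $|q|^{2/h}$. A zero of order $k$ is a cone point of angle $2\pi(1+k/h)$. So $\wX$ is a $\mathrm{CAT}(0)$ space in which geodesics can be extended indefinitely, see \cite{BH}. Its visual boundary $\partial\wX$ is the circle $\partial\pi_1(X)$. Two homotopic closed geodesics are parallel, so $\bl_q$ is well defined.

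Let $Z\subset\wX$ be the set of zeros. A \emph{flat coordinate} is a local coordinate $z$ with $q=dz^h$. Given a flat coordinate at $x\notin Z$ and a point $y\neq x$ of $\wX\cup\partial\wX$, let $\Theta_x(y)\in\R/2\pi\Z$ be the initial direction of the geodesic from $x$ to $y$. The map $\Theta_x$ is continuous. Rays from $x$ with different initial directions never meet again and have different endpoints. Thus points of $\partial\wX$ with distinct directions are in the same cyclic order as their directions.

Set
\[N=h(2g-2),\qquad T=\sys(q)/10,\qquad R(x)=\min\{T,d_q(x,Z)\}.\]
We assume from now on that $T\geq2N+3$. A ball of radius $4T$ injects into $X$, so it contains at most $N$ zeros, counted with multiplicity.

\begin{lemma}\label{lem:integral}
Let $\sigma$ be a unit speed geodesic segment of length at most $2T$, and let $a>0$. Then
\[\int e^{-aR(\sigma(\tau))}\,d\tau\leq\frac{2N+2}{a}.\]
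\end{lemma}

\begin{proof}
At most $N$ zeros lie within distance $T$ of $\sigma$. For such a zero $x_0$, the set of $\tau$ with $d_q(\sigma(\tau),x_0)\leq s$ has measure at most $2s$, so $\int e^{-a\,d_q(\sigma,x_0)}\leq2/a$. Finally, $2Te^{-aT}\leq2/a$.
\end{proof}

Let $I$ be a closed interval of directions of length at most $1$. An \emph{$I$-path} is a unit speed, piecewise straight path in $\wX\setminus Z$ whose direction stays in $I$. Here directions are measured in a flat coordinate which is continued along the path.

\begin{lemma}\label{lem:Ipath}
If $p:[0,L]\to\wX$ is an $I$-path, then $d_q(p(0),p(L))\geq L/2$ and $\Theta_{p(0)}(p(L))\in I$.
\end{lemma}

\begin{proof}
By the Gauss--Bonnet formula, the exterior angles of a polygonal disc in $\wX$ add up to at least $2\pi$. A simple subloop of $p$ would bound a disc for which this sum is at most $\pi+1$. So $p$ is injective.

Let $\vartheta(\tau)\in I$ be the direction of $p$, and let $\sigma$ be the geodesic from $p(0)$ to $p(L)$. We may assume that $\sigma$ does not start in the direction $\vartheta(0)$. Follow $\sigma$ until it first meets $p$ again, at $p(L')$. The two arcs bound a disc, which lies, say, on the left of $p$. Let $\psi,\psi'>0$ be its interior angles at $p(0)$ and $p(L')$. The exterior angles along $\sigma$ are nonpositive, so
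\[(\pi-\psi)+(\pi-\psi')+\vartheta(L')-\vartheta(0)\geq2\pi,\]
where $\vartheta(L')$ is the incoming direction. The initial direction $\vartheta(0)+\psi$ of $\sigma$ therefore lies between $\vartheta(0)$ and $\vartheta(L')$. This proves the second claim.

Applied to reversed subpaths, it shows that the geodesic from $p(0)$ arrives at $p(\tau)$ with direction in $I$. By the first variation formula, $d_q(p(0),p(\tau))$ increases at rate at least $\cos1>1/2$.
\end{proof}

\subsection{Cyclic surfaces and the Frenet frame}
Let $\cK$ be the canonical bundle of $X$. The Higgs bundles of the Hitchin section have adjoint bundle $\ft_\C\oplus\bigoplus_\beta\fg_\beta\otimes\cK^{\mathrm{height}(\beta)}$. A local coordinate $z$ trivializes this bundle, and the Higgs field associated to $q=q(z)dz^h$ is $\phi\,dz$, where
\[\phi=q(z)\Lambda_0+\Lambda_1+\dots+\Lambda_r\in\fg_1.\]
By Baraglia \cite{Baraglia}, the harmonic metric is $e^{2w}$ for a function $w$ with values in $\ii\ft$. In the corresponding unitary frame, the flat connection is $d+F^{-1}dF$ for a map $F$ to $\GC$ with
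\begin{equation}\label{eq:Frenet}
F^{-1}dF=\partial w-\bar\partial w+\Ad(e^{w})\phi\,dz+\Ad(e^{-w})\phi^*d\bar z.
\end{equation}
Once the flat bundle is trivialized over $\wX$, the map $F$ is determined by the coordinate, and a change of coordinate multiplies $F$ on the right by a $\sT$-valued function. The resulting map $F\sT:\wX\to\GC/\sT$ is the \emph{cyclic surface} of $q$, see \cite{LabourieCyclic,CT}. It is $\rho_q$-equivariant, and it projects to the harmonic map $f=F\sK$. In the terminology of \cite{CT}, we call $F$ the \emph{Frenet frame}. For $\PSL(n,\R)$ it is a unitary frame of
\begin{equation}\label{eq:splitting}
\cK^{\frac{n-1}2}\oplus\cK^{\frac{n-3}2}\oplus\dots\oplus\cK^{\frac{1-n}2}.
\end{equation}

By \eqref{eq:bracket}, the flatness of \eqref{eq:Frenet} is the Toda system
\begin{equation}\label{eq:Toda}
\Delta w=2\sum_{j=0}^r|\phi_j|^2e^{2\beta_j(w)}\beta_j^\sharp.
\end{equation}
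The difference of two solutions $w,w'$ does not depend on the coordinate. It satisfies the Bochner formula
\begin{equation}\label{eq:Bochner}
\tfrac12\Delta|w-w'|^2=|d(w-w')|^2+2\sum_{j=0}^r|\phi_j|^2\big(e^{2\beta_j(w)}-e^{2\beta_j(w')}\big)\beta_j(w-w'),
\end{equation}
in which every term on the right is nonnegative.

\begin{lemma}\label{lem:Bochner}
Let $w$ solve \eqref{eq:Toda} for $q=dz^h$ on the disc $|z|<R$, where $R\geq1$. Then $|w|+|dw|\leq Ce^{-cR}$ at $z=0$. In particular, in a flat coordinate at a point $x\in\wX$ with $R(x)\geq1$,
\[\big|F^{-1}dF-H(dz)\big|\leq Ce^{-cR(x)}.\]
\end{lemma}

\begin{proof}
Here $\phi=\Lambda$, so $w'=0$ is a solution. The $\beta_j$ span the dual of $\ii\ft$ and satisfy a positive linear relation, so $\max_j\beta_j(w)\geq c|w|$. Also $s(e^{2s}-1)\geq s^2+s^4$ for $s\geq0$. By \eqref{eq:Bochner}, the function $u=|w|^2$ satisfies
\[\Delta u\geq c_0(u+u^2)\]
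for some $c_0>0$. On a disc of radius $a$, the function $U=24c_0^{-1}a^2(a^2-|z-z_0|^2)^{-2}$ satisfies $\Delta U\leq c_0U^2$ and tends to infinity at the boundary. The maximum principle gives $u\leq U$, and so $u\leq C$ on $|z|\leq R-\frac14$.

On this smaller disc, compare $u$ with a multiple of the Bessel function $I_0(\sqrt{c_0}|z|)$, which solves $\Delta v=c_0v$. This gives $u\leq Ce^{-cR}$ on $|z|\leq\frac12$. There we also have $|\Delta w|\leq C|w|$, and the interior gradient estimate bounds $dw$.

The last statement follows from \eqref{eq:Frenet}, since the open ball of radius $R(x)$ around $x$ is a Euclidean disc.
\end{proof}

Near the zeros, we only need a rough bound.

\begin{lemma}\label{lem:coarse}
If $d_q(x,y)\leq1$, then $|\bd(f(x),f(y))|\leq C$.
\end{lemma}

\begin{proof}
At most $N$ zeros lie within distance $2N+3$ of $x$. So there is $s\in[1,2N+2]$ which differs by at least $1$ from the distance between $x$ and any zero. By the Gauss--Bonnet formula, the circle of radius $s$ around $x$ is a closed curve of length at most $2\pi s(1+N/h)$. We have $R\geq1$ on this circle, so its image under $f$ has length at most $C$ by Lemma \ref{lem:Bochner}. As $f$ is harmonic, its distance to a point of this image is subharmonic. This distance is thus at most $C$ on the whole ball of radius $s$.
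\end{proof}

\subsection{The limit curve}
Hitchin representations are Borel Anosov and positive, by Labourie \cite{LabourieAnosov} and Fock--Goncharov \cite{FG}; see also \cite{GLW}, and \cite{KLP} for the dynamical formulation. We use this in the following form.

\begin{theorem}\label{thm:limitcurve}
Let $\rho:\pi_1(X)\to\sG$ be a Hitchin representation. There is a continuous equivariant map $\xi:\partial\wX\to\Flag$ such that:
\begin{enumerate}
\item For $\gamma\neq1$ with attracting point $\gamma^+$, the element $\rho(\gamma)$ is loxodromic with attracting flag $\xi(\gamma^+)$.
\item If $\gamma_i\to s$ and $\gamma_i^{-1}\to s'$ with $s,s'\in\partial\wX$, then $\rho(\gamma_i)\to\xi(s)$ locally uniformly on the dense open set of flags transverse to $\xi(s')$.
\item Cyclically ordered quadruples of distinct points are sent to positive quadruples.
\end{enumerate}
\end{theorem}

\section{Asymptotic holonomy}\label{s:holonomy}
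Let $\xi$ be the limit curve of $\rho_q$. The next proposition says that, in the Frenet frame at $x$, the flag $\xi(s)$ is nearly determined by the direction in which the geodesic to $s$ leaves $x$. It does not matter which zeros this geodesic meets later. We prove the proposition in \textsection\ref{s:limitcurve}, and derive the main theorems from it here.

\begin{proposition}\label{prop:key}
Let $F$ be the Frenet frame of a flat coordinate at $x\in\wX\setminus Z$. Let $s\in\partial\wX$ and $\theta=\Theta_x(s)$. Then, for $1\leq j\leq r$,
\[\delta_j\big(F(x)^{-1}\xi(s),\eta_\theta\big)\leq Ce^{-c\,a_j(\theta)R(x)}.\]
\end{proposition}

\subsection{Jordan and Cartan projections}
The estimate degenerates near singular directions, where $a_j$ may be small. This is exactly compensated by the factor $a_j$ in \eqref{eq:Pi}.

\begin{lemma}\label{lem:Busemann}
Let $\sigma$ be a unit speed geodesic ray with endpoint $s$. Set $x=\sigma(0)$, $y=\sigma(L)$ and
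\[E_\eta=\bb_\eta(f(y))-\bb_\eta(f(x))-\bd_q(x,y).\]
Then $|E_{\xi(s)}|\leq C(1+L/T)$. Moreover, $\omega_j(E_\eta)\leq C(1+L/T)$ for every $j$ and every flag $\eta$.
\end{lemma}

\begin{proof}
The quantity $E_\eta$ is additive when $[0,L]$ is subdivided, so we may assume that $L\leq T$. It is the integral over $[0,L]$ of
\[e_\eta(\tau)=\frac d{d\tau}\bb_\eta(f(\sigma(\tau)))-H^+(\dot\sigma(\tau)).\]
The set where $R(\sigma(\tau))<1$ is a union of at most $N$ intervals of length at most $2$. By Lemma \ref{lem:coarse}, the integral of $e_\eta$ over this set has norm at most $C$.

At the other times, write $\dot\sigma=e^{\ii\theta}$ in a flat coordinate. Lemma \ref{lem:Bochner} gives
\[e_\eta=\Pi\big(F^{-1}\eta,H(e^{\ii\theta})\big)-H^+(e^{\ii\theta})+O(e^{-cR}).\]
By \eqref{eq:convexity} we have $\omega_j(e_\eta)\leq Ce^{-cR}$, and the second claim follows from Lemma \ref{lem:integral}.

Since $\theta=\Theta_{\sigma(\tau)}(s)$, Proposition \ref{prop:key} and \eqref{eq:Pi} give
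\begin{equation}\label{eq:pointwise}
|e_{\xi(s)}|\leq Ce^{-cR}+C\sum_{j=1}^ra_j(\theta)\,e^{-c\,a_j(\theta)R}.
\end{equation}
The segment $\sigma([0,L])$ has at most $N+1$ straight pieces, and $a_j(\theta)$ is constant on each piece. By Lemma \ref{lem:integral}, the integral of each term of \eqref{eq:pointwise} over each piece is at most $C$, whatever the value of $a_j(\theta)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB} using Proposition \ref{prop:key}]
For Theorem \ref{thmA}, apply Lemma \ref{lem:Busemann} to an axis of $\gamma$, with $s=\gamma^+$ and $L=\ell_q(\gamma)\geq10T$. We have $f(y)=\rho_q(\gamma)f(x)$. By \eqref{eq:Jordan} and Theorem \ref{thm:limitcurve}(1),
\[E_{\xi(s)}=\lambda(\rho_q(\gamma))-\bl_q(\gamma).\]
This proves the inequality. Replacing $q$ by $t^hq$ multiplies $\bl_q$, $\ell_q$ and $\sys(q)$ by $t$, which gives the statement about rays.

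For Theorem \ref{thmB}, extend the geodesic from $x$ to $y$ to a ray. By \eqref{eq:convexity},
\[\omega_j\big(\bd(f(x),f(y))-\bd_q(x,y)\big)=\max_\eta\omega_j(E_\eta).\]
Lemma \ref{lem:Busemann} bounds the right side from above and from below. The $\omega_j$ form a basis of $\fa^*$, so the theorem follows.
\end{proof}

\subsection{Limits along rays}\label{ss:consequences}
Let $\mathcal Q_h$ be the bundle of holomorphic differentials of degree $h$ over Teichm\"uller space. Parreau's compactification of the Hitchin component is defined by the projective classes of the functions $\gamma\mapsto\lambda(\rho(\gamma))$. The first corollary extends the holonomy map continuously to the sphere bundle at infinity of $\mathcal Q_h$.

\begin{corollary}
Suppose that $(X_i,q_i)\to(X,q)$ in $\mathcal Q_h$, with $q\neq0$, and that $t_i\to+\infty$. Then, for every $\gamma\neq1$,
\[t_i^{-1}\lambda\big(\rho_{t_i^hq_i}(\gamma)\big)\longrightarrow\bl_q(\gamma).\]
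\end{corollary}

\begin{proof}
Choose small disjoint discs around the zeros of $q$. Every essential closed curve has a definite length outside these discs, where the metrics of differentials near $q$ are uniformly comparable. So near $(X,q)$ the systole is bounded below, and the length of $\gamma$ is bounded above. By Theorem \ref{thmA}, the continuous functions $q'\mapsto t^{-1}\lambda(\rho_{t^hq'}(\gamma))$ converge to $\bl_{q'}(\gamma)$ uniformly near $(X,q)$.
\end{proof}

Let $f_t$ be the harmonic map associated to $t^hq$. By Theorem \ref{thmB}, these maps have an ultralimit $f_\infty:\wX\to\mathcal B$ when the metric of $\Sym$ is divided by $t$. Here $\mathcal B$ is the asymptotic cone based at $f_t(x_0)$, which is a Euclidean building \cite{Parreau}. Dividing the estimate of Theorem \ref{thmB} by $t$ gives the following.

\begin{corollary}
For all $x,y\in\wX$ we have $\bd(f_\infty(x),f_\infty(y))=\bd_q(x,y)$. In particular, $f_\infty$ is a bi-Lipschitz embedding, and the vector distance is additive along the image of every flat geodesic.
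\end{corollary}

Finally, let $\varphi\in\fa^*$ be positive on $H^+(\C\setminus\{0\})$, for example a fundamental weight. Let $\mathrm{ent}_\varphi(\rho)$ and $\mathrm{ent}_\varphi(q)$ be the exponential growth rates of the number of conjugacy classes, ordered by $\varphi\circ\lambda\circ\rho$ and by $\varphi\circ\bl_q$ respectively. Since $\varphi\circ\bl_q$ is comparable to $\ell_q$, Theorem \ref{thmA} bounds the ratio of these two length functions uniformly in $\gamma$.

\begin{corollary}
As $t\to+\infty$, we have $\mathrm{ent}_\varphi(\rho_{t^hq})=t^{-1}\mathrm{ent}_\varphi(q)+O(t^{-2})$.
\end{corollary}

\subsection{The case $\sG=\sG_2'$}
Here $h=6$, and the cyclic surfaces are the Frenet lifts of equivariant holomorphic curves in $\mathbf H^{4,2}$, see \cite{CT}. Scale $\Lambda$ so that its eigenvalues on $\C^7$ are $0$ and the sixth roots of unity. To a segment with period $v$, associate the three numbers $2|\re(e^{\ii\pi j/3}v)|$, for $j=0,1,2$, in decreasing order. Let $(l_1,l_2,l_3)$ be the sum of these triples over the segments of the geodesic representing $\gamma$. Theorem \ref{thmA} says that the eigenvalues of $\rho_{t^6q}(\gamma)$ on $\R^{4,3}$ have moduli
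\[1,\qquad e^{\pm tl_1+O(1)},\qquad e^{\pm tl_2+O(1)},\qquad e^{\pm tl_3+O(1)}.\]

\subsection{The case $\sG=\PSL(n,\R)$}
We now compute the constant term. In this subsection, constants may depend on $q$ and $\gamma$. We lift Frenet frames locally to $\mathsf{SL}(n,\C)$, and write $\|v\|_x=|F(x)^{-1}v|$ for $v$ in an exterior power of $\C^n$. If $\Xi\in\bigwedge^d\C^n$ represents the $d$-plane of a flag $\eta$, then
\begin{equation}\label{eq:norm}
\omega_d(\bb_\eta(f(x)))=-\log\|\Xi\|_x+\text{constant}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\sigma$ be the axis of $\gamma$ which lifts the given geodesic, with unit speed for $t^nq$. Let $\xi_t$ be the limit curve of $\rho_{t^nq}$. The difference $\lambda(\rho_{t^nq}(\gamma))-t\,\bl_q(\gamma)$ is the integral of $e_{\xi_t(\gamma^+)}$ over a period of $\sigma$. As all directions are regular, \eqref{eq:pointwise} bounds the integrand by $Ce^{-cR}$ where $R\geq1$.

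Fix $L\geq1$. For large $t$, the times at distance more than $L$ from the passages through zeros contribute $O(e^{-cL})$. So consider one passage, say at time $0$ and through a zero of order $k$, and let $S(t,L)$ be the integral over $[-L,L]$. It suffices to show that every sequence $t\to\infty$ has a subsequence along which
\begin{equation}\label{eq:goal}
\lim_{L\to\infty}\lim_{t\to\infty}\omega_d(S(t,L))=\log W_d.
\end{equation}

\emph{The limit surface.} Near the zero there is a coordinate $\zeta$ with $t^nq=\zeta^kd\zeta^n$, defined on discs which exhaust $\C$ as $t\to\infty$. Suppose that $w,w'$ solve \eqref{eq:Toda} for this differential on the flat ball of radius $2L$ around $0$. By Lemma \ref{lem:Bochner}, $|w-w'|\leq Ce^{-cL}$ on the circle of radius $L$. By \eqref{eq:Bochner} and the maximum principle, the same bound holds inside.

Hence the solutions $w_t$ converge smoothly on compact sets to the unique solution on $\C$. After translating by elements of $\GC$, the Frenet frames converge too. From now on, $F$, $f$ and $\|\cdot\|$ refer to the limit.

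Let $\nu=e^{2\pi\ii/(n+k)}$. The rotation $\zeta\mapsto\nu\zeta$ lifts to \eqref{eq:splitting}. It preserves the Higgs field and, by uniqueness, the metric. So it acts on flat sections by a matrix $M$ with $\|Mv\|_{\nu\zeta}=\|v\|_\zeta$. Looking at the fiber of \eqref{eq:splitting} over $0$, we see that the eigenvalues of $M$ are $1,\nu,\dots,\nu^{n-1}$, up to a common factor of modulus one.

\emph{Decaying sections.} Use the flat coordinate $z=\frac n{n+k}\zeta^{(n+k)/n}$, whose argument is defined modulo $2\pi(n+k)/n$. Put $\theta_j=2\pi j/n$. The largest eigenvalue of $H(e^{\ii\theta_j})$ is $2$, and it is simple. Let $\mathsf e_j$ be its eigenline. Any $n$ consecutive lines $\mathsf e_j$ are pairwise orthogonal.

Let $s_t$ be the endpoint of a geodesic ray of $\wX$ which starts along $\arg z=0$. Pass to a subsequence along which the line of the flag $\xi_t(s_t)$ converges to a line $[v_0]$. If $|\arg z|<\pi$, the ray from $z$ to $s_t$ stays within distance $|z|$ of the ray from $0$. It therefore converges to the horizontal ray from $z$. By Proposition \ref{prop:key}, $F(z)^{-1}[v_0]$ is within $Ce^{-c|z|}$ of $\mathsf e_0$.

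Together with Lemma \ref{lem:Bochner}, this shows that $\log\|v_0\|_z+2\re z$ has gradient $O(e^{-c|z|})$ on the region $|z|\geq1$, $|\arg z|<\pi$. It thus has a limit at infinity, which we make zero by scaling $v_0$. Set $v_j=M^jv_0$. By symmetry, as $z\to\infty$ with $|\arg z-\theta_j|<\pi$,
\begin{equation}\label{eq:subdominant}
F(z)^{-1}[v_j]\to\mathsf e_j\qquad\text{and}\qquad\|v_j\|_z\sim\exp\big(-2\re(e^{-\ii\theta_j}z)\big).
\end{equation}
Along a radial ray in a regular direction, \eqref{eq:subdominant} applies to $n$ consecutive indices. The corresponding vectors are asymptotically orthogonal, and their growth rates are distinct and add up to zero. In particular
\begin{equation}\label{eq:unimodular}
|\det(v_{j+1},\dots,v_{j+n})|=1.
\end{equation}

\emph{The limit of $S$.} Let the outgoing half of $\sigma$ have argument $\theta$, so that the incoming half has argument $\theta+\psi$. Let $P$ be the set of the $d$ indices $j$ for which $\theta_j$ is nearest to $\theta$. Let $Q$ be the set of the $n-d$ indices for which $\theta_j$ is nearest to $\theta+\psi$. Write $v_P$ and $v_Q$ for the corresponding wedge products, and $\mu_\pm=\omega_d(H^+(\dot\sigma(\pm1)))$. Since $\omega_{n-d}(H^+(-v))=\omega_d(H^+(v))$, \eqref{eq:subdominant} gives
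\begin{equation}\label{eq:decay}
\|v_P\|_{\sigma(L)}\sim e^{-L\mu_+}\qquad\text{and}\qquad\|v_Q\|_{\sigma(-L)}\sim e^{-L\mu_-}.
\end{equation}
Moreover, the multiples of $v_P$ are the only $d$-vectors whose norm at $\sigma(L)$ is $O(e^{-L\mu_+})$.

Pass to a subsequence along which $\xi_t(\gamma^+)$ converges to a flag $\eta$. The estimate \eqref{eq:pointwise} holds for $\eta$ in the limit. By \eqref{eq:norm}, the $d$-plane of $\eta$ is therefore $[v_P]$.

Proposition \ref{prop:key} also passes to the limit. It shows that $F(\sigma(-L))^{-1}[v_P]$ tends to the sum of the top $d$ eigenlines of $H(\dot\sigma(-1))$. By \eqref{eq:subdominant}, $F(\sigma(-L))^{-1}[v_Q]$ tends to the orthogonal complement of this sum. Hence $\|v_P\|_{\sigma(-L)}\|v_Q\|_{\sigma(-L)}\to|v_P\wedge v_Q|$. Using \eqref{eq:norm} and \eqref{eq:decay}, the left side of \eqref{eq:goal} equals
\[\lim_{L\to\infty}\Big(\log\frac{\|v_P\|_{\sigma(-L)}}{\|v_P\|_{\sigma(L)}}-L\mu_+-L\mu_-\Big)=\log|v_P\wedge v_Q|.\]

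\emph{The determinant.} If $\psi=\pi$, then $P$ and $Q$ are adjacent intervals of integers. As $\theta$ decreases with $\theta+\psi$ fixed, $P$ moves down by one each time $a_d(\theta)$ vanishes. So, up to a shift,
\[P=\{1,\dots,d\}\qquad\text{and}\qquad Q=\{d+m+1,\dots,n+m\}.\]
In an eigenbasis of $M$, the Vandermonde formula gives
\[|\det(v_{j_1},\dots,v_{j_n})|=A\prod_{a<b}|\nu^{j_a}-\nu^{j_b}|,\]
with $A$ independent of the indices. We divide by the case $m=0$, which equals $1$ by \eqref{eq:unimodular}. Only the factors pairing $P$ with $Q$ remain, and their quotient is \eqref{eq:weight}. This proves \eqref{eq:goal}.

Finally, $W_d=1$ when $m=0$ or $m=k$, and these are the only possibilities when $k=1$.
\end{proof}

\section{The limit curve in the Frenet frame}\label{s:limitcurve}
It remains to prove Proposition \ref{prop:key}. We first locate one point of the limit curve in each small sector of regular directions, using a path which stays away from the zeros. Positivity then controls the other points.

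\subsection{Steering around the zeros}

\begin{lemma}\label{lem:steer}
Fix a flat coordinate at $x\in\wX\setminus Z$, set $R_0=R(x)$, and let $I$ be a closed interval of directions of length $\varepsilon\in(0,1]$. There is an infinite $I$-path from $x$ which is a concatenation of straight segments with lengths in $[R_0,2R_0]$, and along which $R\geq c\,\varepsilon R_0$.
\end{lemma}

\begin{proof}
We construct the segments one at a time, keeping their endpoints at distance at least $R_0/4N$ from $Z$. The point $x$ satisfies this condition.

Let $y$ be the last endpoint constructed. There are at most $N$ zeros $x_i$ within distance $3R_0$ of $y$. We can therefore choose $\vartheta\in I$ and $L\in[R_0,2R_0]$ such that, for all $i$,
\[\operatorname{dist}(\vartheta,\Theta_y(x_i))\geq\frac{\varepsilon}{4N}\qquad\text{and}\qquad|L-d_q(y,x_i)|\geq\frac{R_0}{4N}.\]
Take the geodesic segment of length $L$ which leaves $y$ in the direction $\vartheta$. By the $\mathrm{CAT}(0)$ law of cosines, its distance to $x_i$ is at least
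\[d_q(y,x_i)\sin(\varepsilon/4N)\geq c\,\varepsilon R_0.\]
Its distance to every other zero is at least $R_0$. By the choice of $L$, its endpoint is at distance at least $R_0/4N$ from $Z$.
\end{proof}

\begin{lemma}\label{lem:onepoint}
In the setting of Lemma \ref{lem:steer}, suppose that $I$ is at distance at least $\varepsilon$ from the singular directions. Let $\eta_I$ be the common value of $\eta_\vartheta$ for $\vartheta\in I$. Then there is $s\in\partial\wX$ with
\[\Theta_x(s)\in I\qquad\text{and}\qquad\delta\big(F(x)^{-1}\xi(s),\eta_I\big)\leq Ce^{-c\,\varepsilon R_0}.\]
\end{lemma}

\begin{proof}
Since $\delta$ is bounded and $\Theta_x(\partial\wX)$ is the whole circle, we may assume that $\varepsilon R_0$ is larger than any given constant. Let $p$ be the path of Lemma \ref{lem:steer}, with break times $0=\tau_0<\tau_1<\cdots$. Continue the flat coordinate along $p$, and let $F(\tau)$ be the Frenet frame at $p(\tau)$. Then
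\[F^{-1}\dot F=H(e^{\ii\vartheta(\tau)})+D(\tau),\qquad\vartheta(\tau)\in I,\]
where $|D|\leq Ce^{-cR}$ by Lemma \ref{lem:Bochner}. Write $e^{-cR}=e^{-cR/2}e^{-cR/2}$. Bounding the first factor by Lemma \ref{lem:steer} and integrating the second by Lemma \ref{lem:integral}, we obtain
\begin{equation}\label{eq:L1}
\int_{\tau_i}^{\tau_{i+1}}|D|\leq Ce^{-c\,\varepsilon R_0}\qquad\text{for all }i.
\end{equation}

Write $\eta_I=k\eta^+$ with $k\in\sK$ normalizing $\fa$. We use the chart $Y\mapsto k\exp(Y)\eta^+$ around $\eta_I$, where $Y$ lies in the Lie algebra $\fu^-$ of $\sU^-$. For a fixed flag $\eta$ and \emph{decreasing} $\tau$, the flag $F(\tau)^{-1}\eta$ follows the vector field on $\Flag$ generated by $F^{-1}\dot F$.

In the chart, $H(e^{\ii\vartheta})$ generates the linear field $Y\mapsto[H^+(e^{\ii\vartheta}),Y]$. It is self-adjoint, and its eigenvalues are at most $-c\,\varepsilon$ by \eqref{eq:gap}. The field generated by $D$ has norm at most $C|D|$ on the unit ball. So, as long as $|Y|\leq1$,
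\[-\frac d{d\tau}|Y|\leq-c\,\varepsilon|Y|+C|D|.\]
By \eqref{eq:L1}, the integral of the last term over a segment is at most some $\kappa=Ce^{-c\,\varepsilon R_0}$. We may assume that $3\kappa<1$. As the segments have length at least $R_0$, we may also assume that the linear term contracts by a factor of at least $2$ on each of them. If $|Y|\leq2\kappa$ at time $\tau_{i+1}$, it follows that $|Y|\leq3\kappa$ on $[\tau_i,\tau_{i+1}]$, and that $|Y|\leq2\kappa$ at time $\tau_i$. Thus the closed ball $\mathcal O=\{|Y|\leq2\kappa\}$ satisfies
\begin{equation}\label{eq:nested}
F(\tau_i)\,\mathcal O\subset F(0)\,\mathcal O\qquad\text{for all }i.
\end{equation}

By Lemma \ref{lem:Ipath}, a subsequence of $p(\tau_i)$ converges to a point $s\in\partial\wX$ with $\Theta_x(s)\in I$. Choose $\gamma_i\in\pi_1(X)$ such that $\gamma_i^{-1}p(\tau_i)$ stays in a compact set. Since $f=F\sK$ is equivariant, $F(\tau_i)=\rho_q(\gamma_i)\mathsf g_i$ for a bounded sequence $\mathsf g_i\in\GC$. Along a further subsequence, $\gamma_i\to s$, $\gamma_i^{-1}\to s'$ and $\mathsf g_i\to\mathsf g$.

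The set $\mathcal O$ has nonempty interior, so it contains a flag $\eta$ such that $\mathsf g\eta$ is transverse to $\xi(s')$. By Theorem \ref{thm:limitcurve}(2), $F(\tau_i)\eta\to\xi(s)$. We conclude from \eqref{eq:nested} that $F(0)^{-1}\xi(s)\in\mathcal O$.
\end{proof}

\subsection{Trapping the limit curve}

\begin{proof}[Proof of Proposition \ref{prop:key}]
There is nothing to prove if $a_j(\theta)=0$. Otherwise, since $a_j$ is bounded and Lipschitz, it is positive on $J=(\theta-\varepsilon_0,\theta+\varepsilon_0)$ for some $\varepsilon_0=c\,a_j(\theta)\leq1$.

The number of singular directions only depends on $\sG$. So there are closed intervals
\[I_1\subset(\theta-\varepsilon_0,\theta)\qquad\text{and}\qquad I_3\subset(\theta,\theta+\varepsilon_0)\]
of length $\varepsilon=c\,\varepsilon_0$, both at distance at least $\varepsilon$ from the singular directions. The interval $I_4=I_1+\pi$ has the same property. For $i=1,3,4$, Lemma \ref{lem:onepoint} provides $s_i\in\partial\wX$ with $\Theta_x(s_i)\in I_i$ and
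\[\delta\big(F(x)^{-1}\xi(s_i),\eta_{I_i}\big)\leq\kappa,\qquad\text{where }\kappa=Ce^{-c\,a_j(\theta)R(x)}.\]

Put $s_2=s$. As $2\varepsilon_0<\pi$, the directions of $s_1,s_2,s_3,s_4$ are distinct and cyclically ordered. By \textsection\ref{ss:flat}, so are the points themselves.

Write $\eta_{I_1}=k\eta^+$ with $k\in\sK$ normalizing $\fa$, so that $\eta_{I_4}=k\eta^-$. By Theorem \ref{thm:limitcurve}(3), the flags $\eta_i=k^{-1}F(x)^{-1}\xi(s_i)$ form a positive quadruple. Since $I_1$, $I_3$ and $\theta$ all lie in $J$, \eqref{eq:constant} gives
\[\delta_j(\eta_{I_3},k\eta^+)=\delta_j(\eta_\theta,k\eta^+)=0.\]
Hence $\delta(\eta_1,\eta^+)$, $\delta_j(\eta_3,\eta^+)$ and $\delta(\eta_4,\eta^-)$ are at most $\kappa$. By Lemma \ref{lem:squeeze},
\[\delta_j\big(F(x)^{-1}\xi(s),\eta_\theta\big)=\delta_j(\eta_2,\eta^+)\leq C\kappa.\qedhere\]
\end{proof}

\end{document}
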